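\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}

\begin{document}

\title[Resonant interaction of random gravity water waves]{Resonant interaction of random gravity water waves beyond the nonlinear time-scale}
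\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional gravity water-waves problem of infinite depth on a large torus, with Gaussian initial data of steepness $\ep$ and large total energy. For every $\delta>0$ we prove that, with probability close to one, the solution remains smooth up to the time $\ep^{-3+\delta}$. We also prove Hasselmann's law of resonant energy transfer for $\ep^{-2-\delta}\le t\le\ep^{-3+\delta}$: to leading order, the spectrum of a single realization changes by $\ep^4t$ times the collision integral. The proof combines an expansion to arbitrary order around renormalized plane waves with a stability estimate based on the conservation of wave action.
\end{abstract}

\maketitle

\section{Introduction}

Gravity water waves of small steepness $\ep$ interact weakly, and their practical description rests on reduced equations for this interaction. Giannoulis \cite{Gi} derived and justified such equations for three modulated waves up to times of order $\ep^{-1}$, which is the range of the stability estimate of \cite{ASL,La}. As there are no resonant triads, the leading amplitudes are only transported during this time.

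Energy is exchanged more slowly, through the resonant quartets of Phillips \cite{Ph}. For a sea with a continuous spectrum, two further time-scales appear. On the nonlinear scale $\ep^{-2}$ the waves shift each other's phases by amounts of order one. On the kinetic scale $\ep^{-4}$ the spectrum is expected to follow Hasselmann's equation \cite{Ha}, on which ocean wave forecasting is based. Its justification from the water-waves problem is a long-standing question.

For single wave packets, the nonlinear time-scale was reached in \cite{TW,To,DSW}. Much longer existence times are known in three dimensions when the total energy is small \cite{Wu11,GMS,Zh,IPT}, but a homogeneous sea is small only pointwise. Kinetic equations have been derived for semilinear Schr\"odinger equations \cite{LS,BGHS,CG,DH1,DH2,DH3}, and one-dimensional models are treated below the kinetic time in \cite{Va,VW,Lu}. For random water waves of large energy, the closest work is that of Deng, Ionescu and Pusateri \cite{DIP1,DIP2}. They prove existence up to the time $\ep^{-8/3+}$ for a two-dimensional fluid, without deriving a kinetic law. They remark that for a three-dimensional fluid their approach would stop at $\ep^{-2}$, because the resonant quartets obstruct the energy estimate. In the present paper we go beyond this barrier by almost a full power of $\ep$, and we identify the transfer of energy on the resulting time interval.

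\medskip

Let $\T=(\R/2\pi L\Z)^2$. In Zakharov's variables \cite{Za}, the surface elevation $\zeta$ and the trace $\psi$ of the velocity potential, the problem of infinite depth reads
\begin{equation}\label{wwe}
\pl_tU=F(U),\quad U=\begin{pmatrix}\zeta\\ \psi\end{pmatrix},\quad
F(U)=\begin{pmatrix}G[\zeta]\psi\\[2pt] -\zeta-\frac12|\nabla\psi|^2+\frac{(G[\zeta]\psi+\nabla\zeta\cdot\nabla\psi)^2}{2(1+|\nabla\zeta|^2)}\end{pmatrix},
\end{equation}
where $G=G[\zeta]$ is the Dirichlet-Neumann operator. The system is Hamiltonian, with $H=\frac12\int(\zeta^2+\psi G\psi)$ and symplectic form $\sigma(U,U')=\int(\zeta\psi'-\psi\zeta')$. Since $G$ depends only on $\nabla\zeta$, the conditions $\int\zeta=\int\psi=0$ are preserved, and we impose them. We write
\[
a=\tfrac1{\sqrt2}\big(|D|^{-1/4}\zeta+\ii|D|^{1/4}\psi\big)=|\T|^{-1/2}\sum_\xi a_\xi\ee^{\ii\xi\cdot x},\qquad \xi\in L^{-1}\Z^2\setminus\{0\}.
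\]
The linearized problem is $\ii\pl_ta_\xi=\omega(\xi)a_\xi$ with $\omega(\xi)=|\xi|^{1/2}$. We take the data
\begin{equation}\label{data}
a_\xi(0)=\ep\sqrt{n(\xi)}\,g_\xi ,
\end{equation}
where the $g_\xi$ are independent standard complex Gaussians. The spectrum of $U$ is measured by
\[
\cS_\varphi(U)=\ep^{-2}L^{-2}\sum_\xi\varphi(\xi)|a_\xi|^2,\qquad\varphi\in C_b(\R^2;\R).
\]

Hasselmann's equation is $\pl_\tau n=\cC(n)$ with $\tau=\ep^4t$. In weak form,
\begin{equation}\label{coll}
\begin{gathered}
\langle\cC(n),\varphi\rangle=\frac1{16\pi^3}\int_{\R^6}\mathcal A\;\boldsymbol\delta(\omega_1+\omega_2-\omega_3-\omega_4)\,d\xi_1d\xi_2d\xi_3,\\
\mathcal A=\cT(\xi_1,\xi_2,\xi_3,\xi_4)^2(\varphi_1+\varphi_2-\varphi_3-\varphi_4)\big(n_3n_4(n_1+n_2)-n_1n_2(n_3+n_4)\big).
\end{gathered}
\end{equation}
Here $\xi_4=\xi_1+\xi_2-\xi_3$, an index $j$ means evaluation at $\xi_j$, and $\cT$ is the four-wave kernel of \cite{Za,Kr}, given in the Appendix. Our main result, Theorem \ref{main}, states that with probability close to one the solution of \eqref{wwe}, \eqref{data} is smooth for $t\le\ep^{-3+\delta}$ and satisfies
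\[
\cS_\varphi(U(t))=\cS_\varphi(U(0))+\ep^4t\,\big(\langle\cC(n),\varphi\rangle+o(1)\big),\qquad \ep^{-2-\delta}\le t\le\ep^{-3+\delta},
\]
under the following assumptions.

\begin{notation}\label{not}
(1) We fix $0<\delta<\frac12$, $A\ge3$ and a Lipschitz function $n\ge0$ with compact support. We assume that $\ep$ is sufficiently small and that $\ep^{-3}\le L\le\ep^{-A}$. All constants are independent of $\ep$ and $L$. We set $T_*=\ep^{-3+\delta}$ and $\rho=\ep^{\delta/6}$.

(2) An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\ep^K)$ for every $K$. We write $X\prec Y$ if $X\le\ep^{-c}Y$ for every $c>0$ and small $\ep$. For random $X$ this is required w.o.p.

(3) A \emph{mode} $\alpha=(\iota,\xi)$ consists of a sign $\iota=\pm$ and a momentum $\xi\ne0$, and $\bar\alpha=(-\iota,-\xi)$. We identify $U$ with the family $z$ given by $z_{(+,\xi)}=a_\xi$, $z_{\bar\alpha}=\overline{z_\alpha}$, and put $n_\alpha=n(\iota\xi)$. Then \eqref{wwe} reads $\pl_tz=\{z,H\}$, where $\{K,K'\}=-\ii\sum_\alpha\iota\,\pl_{z_\alpha}K\,\pl_{z_{\bar\alpha}}K'$. A Hamiltonian of degree $d$ is identified with its symmetric symbol through
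\[
K_d=\frac{|\T|^{1-d/2}}{d!}\sum_{\xi_1+\dots+\xi_d=0}K_d(\alpha_1,\dots,\alpha_d)\,z_{\alpha_1}\cdots z_{\alpha_d}.
\]
It is \emph{admissible} if its symbol is $O(\min_j|\xi_j|^{1/4}\max_j\langle\xi_j\rangle^C)$. We write $I_\varphi=\sum_\xi\varphi(\xi)|z_{(+,\xi)}|^2$. An \emph{observable} is a formal series $O=\sum_{j\ge1}O_j$ with polynomially bounded symbols,
\[
O_j(z)(x)=|\T|^{-j/2}\sum O_j(\alpha_1,\dots,\alpha_j)\,z_{\alpha_1}\cdots z_{\alpha_j}\ee^{\ii(\xi_1+\dots+\xi_j)\cdot x}.
\]

(4) We fix $2<p_0<\infty$ with $2A/p_0\le\delta/20$ and use the norms
\[
|U|_{\cW^k}=|\zeta|_{W^{k,p_0}}+\big||D|^{1/2}\psi\big|_{W^{k,p_0}},\qquad \|(q,p)\|_s=|q|_{H^{s-1/4}}+|p|_{H^{s+1/4}}.
\]
\end{notation}

The article is organized as follows. In Section \ref{S2} we construct an approximation with an arbitrarily small polynomial residual. The main point is a power counting for graphs in which each free momentum gains a factor $T_*^{-1/3}$. In Section \ref{S3} we derive the law \eqref{coll} for this approximation. In Section \ref{S4} we show that the true solution stays close to it. There we do not try to remove the resonant quartets from an energy estimate. Low frequencies of the error are controlled by the derivative of the approximation with respect to its data. High frequencies are controlled by the wave action, and higher derivatives by vector fields transported with the fluid.

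Several tools come from earlier work. A renormalization depending on the wave vector is used in \cite{DIP2}. The separation of vertices with small momentum transfer, and the cancellation in Step 3 below, follow the treatment of small gaps and irregular chains by Deng and Hani \cite{DH2,DH3}. The adiabatic invariance of wave action is Whitham's principle \cite{Wh}, which we implement by Taylor's decoupling \cite{Ta}. Deducing polynomial bounds from a gain of derivatives is an idea of Bourgain \cite{Bo}.

\section{Expansion and estimates for the residuals}\label{S2}

We begin with two lemmas on the structure of \eqref{wwe}. They are essentially classical. Since we need uniformity in $L$, we give their proofs in the Appendix.

\begin{lemma}\label{DN}
{\rm(1)} For each $k$, the operator $|D|^{-1/2}G[\zeta]|D|^{-1/2}$ is a bounded analytic function of $\nabla\zeta$ on a ball of $W^{k,\infty}$, with values in the bounded operators on $W^{k,p_0}$ and on $H^s$, $|s|\le k$.

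{\rm(2)} For each $\kappa$, $G[\zeta]$ is the sum of a bounded operator $H^{-\kappa}\to H^\kappa$ and a classical pseudodifferential operator with principal symbol
\[
\ell=\big((1+|\nabla\zeta|^2)|\xi|^2-(\nabla\zeta\cdot\xi)^2\big)^{1/2}.
\]
The full symbol depends smoothly on finitely many derivatives of $\nabla\zeta$ at $x$. The bounds are uniform for $\nabla\zeta$ in a small ball of some $W^{k,\infty}$.
\end{lemma}

Let $B=(G\psi+\nabla\zeta\cdot\nabla\psi)/(1+|\nabla\zeta|^2)$ and $V=\nabla\psi-B\nabla\zeta$. The shape derivative formula \cite{La05,La} gives
\begin{equation}\label{lin}
F'(U)\begin{pmatrix}q\\ \dot\psi\end{pmatrix}=\begin{pmatrix}Gp-\nabla\cdot(Vq)\\ -q-V\cdot\nabla\dot\psi+BGp-Bq\nabla\cdot V\end{pmatrix},\qquad p=\dot\psi-Bq.
\end{equation}
By Lemma \ref{DN} there is an absolute $k_0$ with the following property. On a small ball of $\cW^{k+k_0}$, the maps $F$, $(B,V)$ and $F'$ are bounded and analytic, with values in $\cW^k$, in $W^{k,p_0}$, and in the operators $H^{s+1}\to H^s$, $|s|\le k$, respectively.

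\begin{lemma}\label{NF}
There is a formal symplectic change of variables $z=\Psi(w)=w+\dots$, with polynomially bounded symbols, such that
\[
H\circ\Psi=I_\omega+K_4+K_5+\dots
\]
with admissible $K_d$. The symbol $K_4$ is real and continuous, and it vanishes unless two signs are $+$ and two are $-$. The kernel
\[
\cT(\xi_1,\xi_2,\xi_3,\xi_4)=\tfrac12K_4\big((-,-\xi_1),(-,-\xi_2),(+,\xi_3),(+,\xi_4)\big)
\]
is such that $\cT(\xi,\eta,\xi,\eta)$ is Lipschitz in $\xi$, with constant $O(N^C)$ for $|\xi|,|\eta|\le N$.
\end{lemma}

The mean frequency shift caused by the sea is $\ep^2\nu$, where
\begin{equation}\label{nu}
\nu(\xi)=2|\T|^{-1}\sum_\eta\cT(\xi,\eta,\xi,\eta)\,n(\eta).
\end{equation}
It is not a perturbation for $t\gg\ep^{-2}$, so we include it in the linear flow. Let $\ep z^0$ be the data \eqref{data}. We introduce a formal parameter $\lambda$ and define $w=\sum_{m\ge1}\lambda^mw^{(m)}$ by
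\begin{equation}\label{formal}
\pl_tw=\{w,\,H\circ\Psi+(\ep^2-\lambda^2)I_\nu\},\qquad w(0)=\Psi^{-1}(\lambda z^0).
\end{equation}
Thus $w^{(1)}_\alpha=\ee^{-\ii t\varpi_\alpha}z^0_\alpha$, with $\varpi_\alpha=\iota\big(\omega(\xi)+\ep^2\nu(\iota\xi)\big)$. For an observable $O$, let $O^{(m)}(t,x)$ be the coefficient of $\lambda^m$ in $O(w(t))(x)$. It is a polynomial of degree at most $m$ in the Gaussians, with frequencies of size $O(m)$. In the same way we write $\Psi(w)=\sum\lambda^mU^{(m)}$.

In this section we use the parameters
\[
\ep^{-1}\le T\le T_*,\qquad h=T^{-1/3},\qquad r=h^2.
\]
We also fix a vector $u\in\R^2$ of size $O(1)$ and allow the sign $\iota=0$, with $\varpi_{(0,\xi)}=\ep^2u\cdot\xi$. A \emph{normalized} sum or count carries a factor $|\T|^{-1}$ for each free momentum.

\begin{lemma}\label{count}
Let $\iota\ne0$, $N\ge1$, $c\in\R$ and $k\in L^{-1}\Z^2$. Consider the $\eta$ with $|\eta|,|k-\eta|\le N$ and
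\[
|\varpi_{(\iota,\eta)}+\varpi_{(\iota',k-\eta)}-c|\le1/T .
\]
Their normalized number is $\lesssim N^CT^{-1}\log T$ if $\iota'\ne-\iota$. It is $\lesssim N^C(|k|T)^{-1}$ if $\iota'=-\iota$ and $|k|>r$.
\end{lemma}

\begin{proof}
If $N$ exceeds a small fixed power of $\ep^{-1}$, the claim is trivial. Otherwise the contribution of $\nu$ and $u$ has Lipschitz constant $o(rN^{-3/2})$, because $r\ge\ep^{2-2\delta/3}$.

Put $f=\iota\omega(\eta)+\iota'\omega(k-\eta)$. The inverse of $\nabla\omega$ is $v\mapsto v/(4|v|^3)$. Hence $|\nabla f|\gtrsim N^{-3/2}\varrho$, where $\varrho=1$, $|k|$, $|2\eta-k|$ for $\iota'=0$, $-\iota$, $\iota$, respectively. For dyadic $\varrho\ge r$, cover the region by the four sets $\pm\pl_jf\gtrsim N^{-3/2}\varrho$. These are semialgebraic of bounded complexity, so they meet each line in direction $j$ in boundedly many intervals. On each interval the perturbed function is monotone with comparable slope, and we count $O(1+LN^{3/2}/(\varrho T))$ points.

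There are $O(LN)$ lattice lines, and only $O(L\varrho)$ if $\iota'=\iota$. Since $L\ge T$, summation gives the claim. For $\iota'=\iota$, the remaining region $\varrho\le r$ contributes $O(r^2)=O(1/T)$.
\end{proof}

\begin{lemma}\label{time}
Let $\mathcal I(\Omega)=\int_{0<\tau_m<\dots<\tau_1<t}\ee^{-\ii\sum\tau_j\Omega_j}d\tau$, where $t\le T$. For $R\ge2$,
\[
\sum_{c\in T^{-1}\Z^m,\ |c|\le R}\ \sup_{|\Omega-c|_\infty\le1/T}|\mathcal I(\Omega)|\lesssim T^m\log^{m+1}(RT).
\]
\end{lemma}

\begin{proof}
Put $\Sigma_j=\Omega_1+\dots+\Omega_j$ and $\Sigma_0=0$. Then $\mathcal I$ is the convolution of the functions $\mathbf 1_{s>0}\ee^{-\ii s\Sigma_j}$, $0\le j\le m$, evaluated at $t$. Multiplying by $\ee^{-t/T}$ and using Fourier inversion, as in \cite{EY}, we get $|\mathcal I|\lesssim\int_\R\prod_{j=0}^m|y+\Sigma_j+\ii/T|^{-1}dy$. Now sum over the partial sums of $c$ and integrate in $y$.
\end{proof}

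Let $\phi_N$ be an independent random datum of the same form as $z^0$, with spectrum $\mathbf 1_{|\xi|\le N}$. We denote by $\mathrm D$ the derivative with respect to $z^0$, with $\nu$ held fixed.

\begin{proposition}\label{moments}
For a fixed observable $O$ and fixed $m$, the following estimates hold uniformly in $t\le T$, $x\in\T$ and $N\ge1$.
\begin{enumerate}
\item $\E|O^{(m)}|^2\prec h^{2-2m}$ and $\E|\mathrm DO^{(m)}\phi_N|^2\prec N^{C}h^{2-2m}$.
\item If $O_1=0$ and $m\ge3$, then $|\E O^{(m)}|\prec h^{3-m}$, and the spatial mean of $O^{(m)}$ has variance $\prec L^{-2}h^{2-2m}$.
\item If $O_1=0$, put $\tilde O^{(2)}=O^{(2)}-\E O^{(2)}$ and $\tilde O^{(m)}=O^{(m)}$ for $m\ge3$. Then, for $|c|\le T^3$,
\[
\E\Big|\int_0^T\ee^{\ii c\tau}\tilde O^{(m)}(\tau,x+\ep^2u\tau)\,d\tau\Big|^2\prec h^{-2m}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Diagrams.} Iterating Duhamel's formula in \eqref{formal}, we write $O^{(m)}$ as a finite sum over ordered trees, and a sum over the modes on their lines. The leaves carry factors $z^0_\alpha$. The \emph{top} comes from a term $O_j$. It has $j$ children and one more half-line, to which we give the sign $0$ and minus the total momentum of the children. Its degree is $d=j+1$. The other vertices are initial vertices of degree $d\ge3$, from $\Psi^{-1}$, \emph{time vertices} of degree $d\ge4$, from $K_d$, and counterterms, from $-\lambda^2I_\nu$.

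If a time vertex $v$ has parent mode $\alpha_0$ and children $\alpha_1,\dots,\alpha_{d-1}$, its half-lines carry the modes $\bar\alpha_0,\alpha_1,\dots,\alpha_{d-1}$. It contributes
\[
-\ii\iota_0\frac{|\T|^{1-d/2}}{(d-1)!}K_d(\bar\alpha_0,\alpha_1,\dots,\alpha_{d-1})\,\ee^{-\ii\tau_v\Omega_v},
\]
where $\Omega_v$ is the sum of $\varpi$ over its half-lines. The times $\tau_v$ decrease down the tree. In (3) the tops are also integrated in time, with phases of the same form up to $\pm c$. We split the time integral according to the total order of all times, and regard this order as part of the diagram.

By Wick's theorem, each expectation is a sum over pairings of the leaves of one tree or of two trees. A pair $\alpha,\bar\alpha$ has weight $n_\alpha$. For second moments we join the two half-lines of sign $0$. In the second estimate of (1) there is one special pair, with one leaf in each tree and weight $\mathbf 1_{|\xi|\le N}$; elsewhere we take $N=1$. We obtain a connected graph with momentum conserved at each vertex. The powers of $|\T|$ make the sum over its free momenta a normalized sum. All momenta are $O(N)$.

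Multiply each tree by $h^{m-1}$ in (1), by $h^{m-3}$ in (2) and by $h^m$ in (3). Once the cancellations of Step 3 have been made, Lemma \ref{time} replaces each time integration by a factor $T=h^{-3}$ and a condition
\begin{equation}\label{res}
|\Omega_v-c_v|\le1/T,
\end{equation}
at a logarithmic cost. Since $m=j+\sum(d-2)$, with the sum over the vertices below the top, each vertex then has a weight $h^{b_v}$, where
\[
b_v=\begin{cases}d-5&\text{for a time vertex from }K_d,\\ d-2&\text{for an initial vertex, or a top in (1)},\\ d-4&\text{for a top in (2) or (3)}.\end{cases}
\]
We must bound the weighted sums by $1$, and by $L^{-2}h^{-4}$ in the case of the variance. Here and below we omit factors $N^C$ and logarithms.

\emph{Step 2: Slow lines and clusters.} The half-lines of a $K_4$-vertex can be split in two ways into pairs of opposite signs. The modulus of the total momentum of such a pair is a \emph{gap}. Let $\chi_1,\chi_2$ indicate that the respective gap is at most $r$, and write $1=\chi_1+\chi_2+(1-\chi_1-\chi_2)$. The last term defines a \emph{regular} vertex, whose gaps are either both $>r$ or both $\le r$. By symmetry the first two terms combine to a \emph{slow} vertex, with coefficient
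\[
-\ii\iota_0|\T|^{-1}K_4(\bar\alpha_0,\alpha_1,\alpha_2,\alpha_3)\mathbf 1_{|\xi_1+\xi_2|\le r},\qquad(\iota_1,\iota_2,\iota_3)=(+,-,\iota_0).
\]
We cut a slow vertex into an \emph{output}, which joins its first two children, and an \emph{input}, which joins its parent to its third child. They are connected by a \emph{slow line}, of weight $h^{-1}$ and with momentum of modulus at most $r$. We discard \eqref{res} at slow vertices.

We treat the tops in the same way in (2), and in the part of (3) where the line of sign $0$ has momentum of modulus at most $r$. Each top then becomes an output of degree $j$ and weight $h^{j-2}$. It is joined by a slow line of weight $h^{-1}$ to one new point, the \emph{root}. The remaining tops in (3) are called \emph{fast}.

The components left after deleting the slow lines are the \emph{clusters}. The root cluster is the root point if there is one, and otherwise the cluster containing the tops. Every other cluster contains an output, as one sees by moving up the tree. We suppress vertices of degree two, since they only shift the momentum along a line. A cluster that is then a circle without vertices is \emph{bare}. Vertices of degree $d\ge3$ with weight $h^{d-2}$ are called \emph{instantaneous}.

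\emph{Step 3: Two cancellations.} If the first two children of a slow vertex are leaves paired with each other, summation over their momentum gives $-\ii\iota_0\lambda^2\nu(\iota_0\xi_0)$. So these diagrams cancel exactly against those with counterterms, and we omit both.

Now consider a bare non-root cluster with exactly one output. It consists of two chains of inputs, which descend from the output and end in two paired leaves. There is at least one input. Otherwise we would have either a self-pairing just omitted or the term $\E O^{(2)}$, which does not occur in (2) and is subtracted in (3).

Let $v$ be the earliest input, with parent mode $\alpha_0$. Its third child is a leaf $\alpha_3$, and the other chain ends in the leaf $\bar\alpha_3$. Move $v$, with the subtrees of its first two children, to the bottom of the other chain. Give it the parent mode $\bar\alpha_3$ and the third child $\bar\alpha_0$. The first chain now ends in the leaf $\alpha_0$, and the order of times remains compatible with the tree.

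The half-lines of $v$ carry the same four modes as before. Thus the graph, symbols, cutoffs and phases are unchanged. The factor $\iota_0$ changes sign, and $n_{\alpha_3}$ is replaced by $n_{\alpha_0}$. The sum of the two diagrams therefore contains the factor
\begin{equation}\label{twist}
n_{\alpha_3}-n_{\alpha_0}=O(r).
\end{equation}
These involutions commute for different clusters. Summing over their orbits, we gain \eqref{twist} for every such cluster.

\emph{Step 4: The sum inside a cluster.} Fix the momenta of all slow lines. We say that a cluster has \emph{exponent} $\mu$ if its weighted normalized sum is $O(h^\mu)$. Bare clusters and the root point have exponent $0$.

In any other cluster, order the vertices so that each one after the first is adjacent to an earlier one, and choose the momenta vertex by vertex. At a vertex $v$ of degree $d$, divide the half-lines into classes as follows. A half-line leading to an earlier vertex is a class by itself. The two ends of a loop form a class. The others are grouped according to the component, of the graph of later vertices, to which they lead.

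The earlier choices determine the total momentum of each class. So there remain $l_v=d-\#\{\text{classes}\}$ free momenta at $v$. We have $l_v\le d-1$, and $l_v\le d-2$ unless $v$ is first. Moreover $\sum l_v=1+\sum(d-2)/2$, since both sides count the independent cycles. If the normalized sum at $v$ is $O(h^{\gamma_v})$, the cluster has exponent
\begin{equation}\label{mu}
\mu=\sum_v(b_v+\gamma_v)=1+\sum_ve_v,\qquad e_v=b_v+\gamma_v+\frac{d-2}2-l_v .
\end{equation}
We may always take $\gamma_v=0$. Where \eqref{res} is imposed, we can do better:
\begin{itemize}
\item[(a)] $\gamma_v=3$ if a class contains two half-lines whose signs are not $+$ and $-$. This includes every class with at least three elements.
\item[(b)] $\gamma_v=1$ if a class of two half-lines has total momentum of modulus $>r$.
\item[(c)] $\gamma_v=4$ if $v$ is regular and has a class of two opposite signs with gap $\le r$.
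\end{itemize}
Here (a) and (b) follow from Lemma \ref{count} after fixing all other momenta. In (c) the second gap confines the free momentum to a disc of radius $r$.

For a \emph{regular vertex}, $e_v=\gamma_v-l_v$. By (a)--(c) this is nonnegative, with one exception: $v$ is first and has two classes of two opposite signs, with gap $>r$. In that case $e_v=-1$.

For a \emph{$K_d$-vertex with $d\ge5$} we have $e_v\ge0$ in any position. Indeed, if (a) applies, then $e_v\ge(d-4)/2$. Otherwise $l_v\le\lfloor d/2\rfloor$, which suffices unless $d=5$ and the classes have sizes $1,2,2$. In this case we need $\gamma_v\ge\frac12$. If the single half-line has momentum of modulus $>2r$, then (b) applies. If not, admissibility gives a factor $r^{1/4}=h^{1/2}$.

For an \emph{instantaneous vertex}, $e_v\ge(d-4)/2$ if it is first, and $e_v\ge(d-2)/2$ otherwise.

For a \emph{fast top}, $e_v\ge-\frac12$. This is clear if (a) applies. Otherwise the half-line of sign $0$ is a class by itself and $l_v\le(d-1)/2$. This suffices unless $d=3$ and $l_v=1$, and then (b) applies.

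We now choose the first vertex. If the cluster contains the two fast tops, we start at one of them and get $\mu\ge0$. In all other cases we start at a $K_d$-vertex with $d\ge5$ if there is one, and get $\mu\ge1$. Failing that, we start at an instantaneous vertex if there is one, and again get $\mu\ge1$. For if its degree is $3$, there is a second vertex of odd degree, which compensates the loss $\frac12$.

Finally, if all vertices are regular, then $\mu\ge1$ unless the first vertex is the exception above. We then call the cluster \emph{exceptional}, and $\mu\ge0$. The first vertex of an exceptional cluster separates it into two parts, and each part receives from slow lines a total momentum of modulus $>r$. So at least four ends of slow lines with nonzero momentum lie in this cluster.

\emph{Step 5: The sum over slow momenta.} Consider the connected graph formed by the clusters and slow lines. Let it have $P$ non-root clusters and $\Lambda$ independent cycles, hence $P+\Lambda$ lines. The normalized sum over slow momenta is $O(r^{2\Lambda})=O(h^{4\Lambda})$.

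Each slow line starts at one output, and each non-root cluster has an output. So at most $\Lambda$ non-root clusters have more than one output. There are also at most $\Lambda$ exceptional clusters. Indeed, bridges carry zero momentum. After deleting the bridges and the isolated points, all degrees are at least two and $\sum(\deg-2)\le2\Lambda$, while exceptional clusters have degree at least four.

All remaining non-root clusters gain a factor $h$, by Step 4 or by \eqref{twist}. The diagram is therefore bounded by
\[
h^{-(P+\Lambda)}\,h^{4\Lambda}\,h^{P-2\Lambda}=h^\Lambda\le1 .
\]
In the variance, only pairings that connect the two trees occur. The root then lies on a cycle whose momentum is forced to be zero, so one factor $h^4$ is replaced by $L^{-2}$. This proves all the estimates.
\end{proof}

For a large integer $M$ we define the approximation
\[
U_a=\sum_{m=1}^M\ep^mU^{(m)} .
\]
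It has exactly the data \eqref{data}. From now on, the exponent $C$ in a factor $\ep^{-C}$ is always independent of $M$. Operators on pairs of mean zero have adjoints $J^\dagger$ with respect to $\sigma$.

\begin{corollary}\label{approx}
For each $M$ there are $\kappa$ and random operators $J(t)$ such that, for each $k$, the following holds w.o.p.\ for all $t\le T_*$, $j\le k$ and $|s|\le k$:
\begin{gather}
|\pl_t^jU_a|_{\cW^k}\le\ep^{1-\delta/10},\qquad|\pl_tU_a-F(U_a)|_{H^k}\le\ep^{-C}\rho^M,\label{resid}\\
|J|\le\ep^{-C},\qquad|\pl_tJ-F'(U_a)J|+|JJ^\dagger-\mathrm{Id}|\le\ep^{-C}\rho^M.\label{J}
\end{gather}
The norms in \eqref{J} are operator norms $H^{s+\kappa}\to H^s$.
\end{corollary}

\begin{proof}
Take $T=T_*$, so that $\ep=h\rho^2$. Space derivatives of observables are observables. By \eqref{formal}, $\pl_tO^{(m)}$ is a combination of coefficients of observables of orders $m$ and $m-2$. All moments of a Gaussian polynomial of bounded degree are comparable. So Proposition \ref{moments}(1), Sobolev's inequality in $(t,x)$ and Markov's inequality give
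\begin{equation}\label{sup}
\sup_{t\le T_*,\,x}|\pl_{t,x}^\beta O^{(m)}|\prec h^{1-m}.
\end{equation}
As $L^{2/p_0}\le\ep^{-\delta/20}$, this gives the first bound in \eqref{resid}. It also shows that $U_\lambda=\sum_{m\le M}\lambda^mU^{(m)}$ is small in each $\cW^k$ for complex $|\lambda|\le\ep/\rho$.

As formal series, $\pl_t\Psi(w)=F(\Psi(w))+(\ep^2-\lambda^2)\Upsilon(w)$, where $\Upsilon=\{\Psi,I_\nu\}$. Hence $\pl_tU_a$ is the Taylor polynomial of degree $M$ of $F(U_\lambda)$, evaluated at $\lambda=\ep$, plus
\[
\ep^{M+1}\Upsilon^{(M-1)}+\ep^{M+2}\Upsilon^{(M)} .
\]
Cauchy's estimate and \eqref{sup} give the bound for the residual. Passing from $\cW^k$ to $H^k$ costs only a fixed power of $L$.

Put $J_m=\mathrm DU^{(m+1)}$ and $J=\sum_{m<M}\ep^mJ_m$. The second estimate in Proposition \ref{moments}(1) controls the Hilbert-Schmidt norm of $J_m$ restricted to frequencies $\le N$. As before, w.o.p.\ this norm is at most $\ep^{-C}h^{-m}N^{C_m}$ for all $t\le T_*$ and all dyadic $N$. Since $J_m$ moves frequencies by $O(m)$, it maps $H^{s+C_m+1}$ to $H^s$ for every $s$, with norm at most $\ep^{-C}h^{-m}$. The same holds for $\mathrm D\Upsilon^{(m+1)}$. We now differentiate the formal equation with respect to $z^0$ and repeat the argument for the residual. Finally, the formal flow \eqref{formal} is symplectic, so $\sum_{i+j=m}J_iJ_j^\dagger$ is the identity for $m=0$ and vanishes for $m\ge1$. This gives the last bound.
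\end{proof}

\section{Derivation of the kinetic law}\label{S3}

We now compute the change of the spectrum of $U_a$, order by order.

\begin{proposition}\label{kin}
Let $M$ be large, $\varphi\in C_b(\R^2;\R)$ and $\theta>0$. Then w.o.p., for all $t\in[\ep^{-2-\delta},T_*]$,
\[
\big|\cS_\varphi(U_a(t))-\cS_\varphi(U_a(0))-\ep^4t\langle\cC(n),\varphi\rangle\big|\le\theta\ep^4t .
\]
\end{proposition}

\begin{proof}
Let $O$ be the observable $(2\pi)^2\,\bar a\,\varphi(D)a$ composed with $\Psi$, and let $S_m(t)$ be the spatial mean of $O^{(m)}$. By \eqref{sup},
\[
\cS_\varphi(U_a(t))=\sum_{m=2}^M\ep^{m-2}S_m(t)+O(\ep^{-C}\rho^M),
\]
and $S_2=\cS_\varphi(U_a(0))$. We apply Proposition \ref{moments}(2) with $T=t$. Since $\ep/h\le\rho^2$,
\[
\ep^{m-2}|S_m-\E S_m|\prec(\ep L)^{-1}\le\ep^2\le\ep^\delta\,\ep^4t\qquad(m\ge3).
\]
By \eqref{sup} and a union bound over a grid of mesh $\ep^{10}$, this holds for all $t$ simultaneously. It remains to compute the expectations. They vanish for odd $m$. For $m\ge8$ we have $\ep^{m-2}|\E S_m|\prec\ep^4t\,(\ep/h)^{m-6}$, which is negligible.

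The law of $w^{(1)}$ is invariant under the flow of $I_\varphi$, so
\begin{equation}\label{gauge}
\E\{I_\varphi,K\}(w^{(1)})=0
\end{equation}
for every polynomial $K$. For $m=4$, this removes the terms with a time integral. Hence $\E S_4=O(1)$, which is negligible as well.

\emph{The order $m=6$.} Diagrams without a time integral are $O(1)$. We show that those with one time integral sum to $\prec t^{2/3}$.
\begin{itemize}
\item The contribution of $K_6$ vanishes by \eqref{gauge}.
\item A $K_5$-vertex is accompanied by one instantaneous vertex of degree three. Lines of sign $\pm$ have nonzero momentum and so are not bridges. The two vertices are thus joined by three lines, and rule (a) of Step 4 gains $h^3$.
\item A regular $K_4$-vertex, taken first, gains at least $h$ by (a)--(c).
\item A slow $K_4$-vertex gains $h^4$ unless its slow line is a bridge. In that case the cluster of its output is not bare, and by parity it contains all the instantaneous vertices. The top then lies in a bare cluster with one input of momentum zero, and the factor \eqref{twist} vanishes.
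\end{itemize}

The terms with two time integrals are
\[
L^{-2}\int_{0<\tau'<\tau<t}\E\big\{\{I_\varphi,K_4(\tau)\},K_4(\tau')\big\}(z^0)\,d\tau'd\tau,
\]
where $K_4(\tau)$ is $K_4$ composed with the renormalized linear flow. The counterterms have dropped out by \eqref{gauge} for $I_\nu$. The inner bracket carries the factor $\varphi_1+\varphi_2-\varphi_3-\varphi_4$, which vanishes if two of its legs are paired with each other. Wick's theorem therefore gives exactly
\begin{equation}\label{riemann}
\frac t{16\pi^3}\,L^{-6}\sum_{\xi_1,\xi_2,\xi_3}\mathcal A\;\mathcal K_t(\Omega),\qquad\mathcal K_t(y)=\frac{1-\cos ty}{\pi ty^2},
\end{equation}
where $\Omega=\Omega_0+\ep^2(\nu_1+\nu_2-\nu_3-\nu_4)$ and $\Omega_0=\omega_1+\omega_2-\omega_3-\omega_4$.

\emph{The limit of \eqref{riemann}.} The amplitude $\mathcal A$ has bounded support. Put $k=\xi_1-\xi_3$. For fixed $\xi_2$ and $|k|>r$, Lemma \ref{count} gives $L^{-2}\sum_{\xi_1}\mathcal K_t(\Omega)\lesssim|k|^{-1}$. The region $|k|\le r$ has mass $O(tr^2)=O(t^{-1/3})$. So the measures $L^{-6}\sum\mathcal K_t(\Omega)$ have bounded mass on the support of $\mathcal A$, and mass $O(c+t^{-1/3})$ on $|k|\le c$. Moreover $\mathcal A=O(\min|\xi_j|^{1/2})$. It suffices to treat a compact region where $k$ and all $\xi_j$ stay away from zero.

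There $\mathcal A$ is continuous, $\Omega_0$ is smooth, and $\nabla\Omega_0\ne0$ because $\nabla\omega$ is injective. Since $t/L\to0$, we may replace the sum by an integral. After a partition of unity, we use $\Omega$ as one of the coordinates. As $\Omega-\Omega_0=O(\ep^2)$ in the Lipschitz norm, the push-forward of $\mathcal A\,d\xi$ under $\Omega$ has a density that converges in $L^\infty$ to the continuous density obtained with $\Omega_0$. Since $\mathcal K_t$ is an approximate identity, \eqref{riemann} equals $t(\langle\cC(n),\varphi\rangle+o(1))$, uniformly in $t$ and $L$. The mass bounds also show that \eqref{coll} converges absolutely.
\end{proof}

{\sc Remark \ref{S3}.1.} The term $\ep^2\E S_4$ is the correction of the spectrum by bound waves. The resonant transfer $\ep^4t$ exceeds its size only for $t\gg\ep^{-2}$. This is the reason for the lower bound on $t$. \hfill$\square$

\section{Justification}\label{S4}

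We use the following form of the local theory \cite{Wu99,La05,ABZ1,ABZ2}. Smooth data on a fixed torus generate a unique smooth solution of \eqref{wwe}. It can be continued as long as a sufficiently high fixed Sobolev norm stays bounded and the Taylor coefficient
\[
\mathfrak a=1+D_tB,\qquad D_t=\pl_t+V\cdot\nabla,
\]
stays above $\frac12$. Thus we need only a priori estimates.

Let $U(t)$ be any smooth path, not necessarily a solution. In terms of the good unknown $\mathcal G(q,\dot\psi)=(q,\dot\psi-Bq)$ of \cite{La05}, formula \eqref{lin} gives
\[
\mathcal G\,(\pl_t-F'(U))=(\pl_t-\cM)\,\mathcal G,\qquad\cM\begin{pmatrix}q\\p\end{pmatrix}=\begin{pmatrix}Gp-\nabla\cdot(Vq)\\-V\cdot\nabla p-\mathfrak aq\end{pmatrix}.
\]
Both $F'(U)$ and $\cM$ are antisymmetric with respect to $\sigma$. The next lemma says that the wave action is conserved up to an arbitrarily smoothing error.

\begin{lemma}\label{action}
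For each $\kappa\ge1$ there are $k$, $c$ and $C$, independent of $L$ and $T$, with the following property. Suppose that $|\pl_t^jU|_{\cW^k}\le c$ on $[0,T]$ for $j\le k$. Then smooth solutions of $(\pl_t-\cM)Y=f$ satisfy
\[
\sup_{[0,T]}\|Y\|_0\le C\Big(\|Y(0)\|_0+\int_0^T\|f\|_0\,dt+(1+T)^{1/2}\sup_{[0,T]}\|Y\|_{-\kappa}\Big).
\]
\end{lemma}

\begin{proof}
Conjugate by $\mathrm{diag}(\langle D\rangle^{-1/4},\langle D\rangle^{1/4})$. This preserves $\sigma$ and turns $\|\cdot\|_s$ into the $H^s$-norm. By Lemma \ref{DN}(2), modulo operators of order zero, $\cM$ becomes $-V\cdot\nabla+\mathrm{Op}(\mathbf m)$, where for $|\xi|\ge1$
\[
\mathbf m=\begin{pmatrix}0&\ell|\xi|^{-1/2}\\-\mathfrak a|\xi|^{1/2}&0\end{pmatrix}.
\]
The eigenvalues of $\mathbf m$ are $\pm\ii\gamma$, with $\gamma=(\mathfrak a\ell)^{1/2}$ elliptic of order $\frac12$. We diagonalize $\mathbf m$ by an elliptic operator of order zero. The off-diagonal part of the system then has order zero.

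If the off-diagonal part has order $\mu\le0$, we conjugate by $\mathrm{Id}+Q$, where the symbol of $Q$ is obtained by dividing the off-diagonal entries by $\pm2\ii\gamma$. Then $Q$ and $[D_t,Q]$ have order $\mu-\frac12$, and so does the new off-diagonal part. After finitely many steps we obtain an elliptic operator $P$ that diagonalizes $\pl_t-\cM$ modulo order $-2\kappa$.

Put $\cJ=P^{-1}\mathrm{diag}(\ii,-\ii)P$, with a sufficiently accurate parametrix $P^{-1}$. Then $\cJ$ has principal symbol $\mathbf m/\gamma$, and $R=\pl_t\cJ-[\cM,\cJ]$ has order $-2\kappa$. Only finitely many $L^\infty$-norms of derivatives of the symbols have been used, so the bounds are uniform. By antisymmetry,
\[
\tfrac d{dt}\sigma(\cJ Y,Y)=\sigma(RY,Y)+\sigma(\cJ f,Y)+\sigma(\cJ Y,f)=O\big(\|Y\|_{-\kappa}^2+\|f\|_0\|Y\|_0\big).
\]
G\aa rding's inequality and interpolation give $\mathrm{Re}\,\sigma(\cJ Y,Y)\ge c'\|Y\|_0^2-C\|Y\|_{-\kappa}^2$. Integration in time completes the proof.
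\end{proof}

Together with \eqref{J}, this gives linear stability with a polynomial constant.

\begin{lemma}\label{stab}
For large $M$, the following holds w.o.p. Let $T\le T_*$, and let $W$ be smooth with mean zero, $W(0)=0$ and $(\pl_t-F'(U_a))W=f$. Then
\[
\sup_{[0,T]}|W|_{H^{-1}}\le\ep^{-C}\sup_{[0,T]}|f|_{H^1}.
\]
\end{lemma}

\begin{proof}
For every smooth $\phi$ of mean zero,
\[
\tfrac d{dt}\sigma(W,J\phi)=\sigma(f,J\phi)+\sigma\big(W,(\pl_tJ-F'(U_a)J)\phi\big).
\]
By \eqref{J} this bounds $J^\dagger W$ in $H^{-1-\kappa}$. Writing $W=JJ^\dagger W-(JJ^\dagger-\mathrm{Id})W$, we get
\[
|W|_{H^{-1-2\kappa}}\le\ep^{-C}\big(\sup|f|_{H^1}+\rho^M\sup|W|_{H^{-1}}\big).
\]
Now apply Lemma \ref{action} to $\mathcal GW$, with $2\kappa+2$ in place of $\kappa$. Its hypothesis holds by \eqref{resid}. Since $|W|_{H^{-1}}\lesssim\|\mathcal GW\|_0$ and $\|\mathcal Gf\|_0\lesssim|f|_{H^1}$, the same right-hand side, with a larger $C$, bounds $\sup|W|_{H^{-1}}$. The exponent $C$ is independent of $M$, so the last term is absorbed for large $M$.
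\end{proof}

To control higher derivatives, we need to know that the flow hardly distorts the surface. Let $V_a$ be the horizontal velocity associated with $U_a$.

\begin{lemma}\label{labels}
For each $k$ and large $M$ there is w.o.p.\ a smooth map $\Xi(t,x)$, with $\Xi-x$ periodic, such that
\[
\sup_{t\le T_*}|\nabla\Xi-\mathrm{Id}|_{W^{k,\infty}}+\int_0^{T_*}|(\pl_t+V_a\cdot\nabla)\Xi|_{W^{k,\infty}}\,dt\le\rho .
\]
\end{lemma}

\begin{proof}
Take $T=T_*$. All estimates below hold in $W^{k',\infty}$ for any fixed $k'$. Put $\cR=\nabla|D|^{-1}$ and
\[
O(U)=V-\cR G\psi-V\cdot\nabla\cR\zeta .
\]
This analytic map has no linear part. Composed with $\Psi$, it is an observable. Let $u=\E O^{(2)}$, which is a constant vector; $\ep^2u$ is the mean Stokes drift. Define
\[
\Xi_0=x-\ep^2ut-\cR\zeta_a,\qquad v(t,y)=O(U_a)(t,y+\ep^2ut)-\ep^2u .
\]
By \eqref{resid}, $\cR\zeta_a=O(\ep^{1-\delta/10})$, and $v$ and $\pl_tv$ are $O(\ep^{2-\delta/5})$. Hence
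\begin{equation}\label{Xi0}
(\pl_t+V_a\cdot\nabla)\Xi_0=v(t,\Xi_0)+O(\ep^{3-3\delta/10}).
\end{equation}
The time integral of the error is $O(\ep^{7\delta/10})=o(\rho)$.

We expand $O(U_a)$ as in Corollary \ref{approx} and use Proposition \ref{moments}(3). This gives
\[
\Big|\int_0^T\ee^{-2\pi\ii j\tau/T}v(\tau)\,d\tau\Big|\prec(\ep/h)^2=\rho^4\qquad\text{for all }|j|\le T^3 .
\]
Let $\tilde v$ be the Fej\'er mean of order $\lfloor T^3\rfloor$ of $v$ on $[0,T]$. Its Fourier coefficients are $\prec\rho^4/T$. Since $v$ is Lipschitz in time, $\int_0^T|v-\tilde v|\,dt\lesssim T^{-1}\log T$.

Set $\Theta_0=y$ and $\Theta_m=-\int_0^t\tilde v\cdot\nabla\Theta_{m-1}\,d\tau$. Inserting the Fourier series of $\tilde v$ and applying Lemma \ref{time}, we get $|\Theta_m|\prec\rho^{4m}$ for $m\ge1$. The sum $\Theta=\sum_{m\le m_0}\Theta_m$ satisfies
\[
(\pl_t+\tilde v\cdot\nabla)\Theta=\tilde v\cdot\nabla\Theta_{m_0},
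\]
which is $O(T^{-2})$ for a large fixed $m_0$. By \eqref{Xi0}, the map $\Xi=\Theta(t,\Xi_0)$ has the required properties.
\end{proof}

\begin{lemma}\label{high}
Let $s$ be a sufficiently large integer, and let $M$ be large. Then the following holds w.o.p. If $U$ solves \eqref{wwe}, \eqref{data} on $[0,T]$, where $T\le T_*$, and
\begin{equation}\label{boot}
\sup_{[0,T]}|U-U_a|_{H^{s-1/2}}\le\ep^4,
\end{equation}
then $\sup_{[0,T]}|U|_{H^{s-1/4}}\le\ep^{-C}$.
\end{lemma}

\begin{proof}
By \eqref{resid} and \eqref{boot}, $|U|_{H^{s-1/2}}\le\ep^{-C}$ and $U$ is small in $\cW^{s-3}$. Time derivatives of $U$ are estimated through \eqref{wwe}. Thus Lemma \ref{action} applies to $U$ with $\kappa=1$, if $s$ is large.

For a constant vector $e$, put $\pl=e\cdot\nabla$ and
\[
Y_e=(q_e,p_e)=\big(\pl^s\zeta,\ \pl^s\psi-B\pl^s\zeta-s\,\pl B\,\pl^{s-1}\zeta\big)=\sum_{|\beta|=s}e^\beta Y_\beta .
\]
Let $Y_\beta=(q_\beta,p_\beta)$ and $\cE=1+\sup_t\sum_\beta\|Y_\beta\|_0$. Since $|U|_{H^{s-1/4}}\lesssim\cE+\ep^{-C}$, it suffices to bound $\cE$. Call a quantity \emph{negligible} if it is at most $\ep^{-C}\cE^{1/2}$. The norms $|Y_\beta|_{H^{-1/2}}$ are at most $\ep^{-C}$. Hence $\|Y_\beta\|_{-1}$ is negligible, and by interpolation so is $|p_\beta|_{H^{-1/4}}$. We claim that
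\begin{equation}\label{tensor}
(\pl_t-\cM)Y_e+(\pl V)\cdot\nabla_eY_e\quad\text{is negligible in }\|\cdot\|_0 .
\end{equation}

For the first component, apply $\pl^s$ to $F^1(U)=G[\zeta]\psi$. The chain rule gives
\[
\pl^sF^1(U)=dF^1(U)\pl^sU+s\,[\pl,dF^1(U)]\pl^{s-1}U+R .
\]
In each term of $R$, one factor $U$ carries at most $s-2$ derivatives and the others at most $s/2$. Cauchy's estimates for $F'$ give $|R|_{L^2}\le\ep^{-C}$. With $\tilde p=\pl^{s-1}\psi-B\pl^{s-1}\zeta$, formula \eqref{lin} yields
\[
\pl_tq_e=Gp_e-\nabla\cdot(Vq_e)-s\nabla\cdot(\pl V\,\pl^{s-1}\zeta)+s[\pl,G]\tilde p+R .
\]
The third term is $-\pl V\cdot\nabla_eq_e$, up to a negligible error. The difference $s\nabla\tilde p-\nabla_ep_e$ contains at most $s-1$ derivatives of $\zeta$. So $|\tilde p|_{H^{3/4}}$ is negligible, and therefore so is $|[\pl,G]\tilde p|_{H^{-1/4}}$.

For the second component, write the equation as $\pl_t\psi+\zeta=\mathcal F(\nabla\zeta,\nabla\psi,\pl_t\zeta)$ with a smooth function $\mathcal F$. Its linearization is $-V\cdot\nabla\dot\psi+BD_t\dot\zeta$. Hence
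\[
D_t\pl^s\psi-BD_tq_e+q_e=s\,\pl B\,D_t\pl^{s-1}\zeta-s\,\pl V\cdot(\nabla\pl^{s-1}\psi-B\nabla\pl^{s-1}\zeta)+R' .
\]
Here $R'$ contains at most $s-2$ derivatives of $(\nabla\zeta,\nabla\psi,G\psi)$. By the chain rule as above, $|R'|_{H^{1/4}}\le\ep^{-C}$. Subtracting $D_t(s\,\pl B\,\pl^{s-1}\zeta)$, we find that $D_tp_e+\mathfrak aq_e+\pl V\cdot\nabla_ep_e$ is negligible in $H^{1/4}$. This proves \eqref{tensor}.

We remove the term $\pl V\cdot\nabla_eY_e$ by letting $e$ move with the fluid. Put $Z=(\nabla\Xi)^{-1}e$ and $\mathfrak e=D_tZ-Z\cdot\nabla V$. Applying $D_t$ to $Z\cdot\nabla\Xi=e$ gives $\mathfrak e\cdot\nabla\Xi=-Z\cdot\nabla D_t\Xi$. By Lemma \ref{labels} and \eqref{boot}, $\int_0^T|\mathfrak e|_{W^{1,\infty}}dt=o(1)$.

Let $Y_Z=\sum Z^\beta Y_\beta$. Substituting $Z$ for $e$ in the polynomial identity \eqref{tensor}, we get
\[
(\pl_t-\cM)Y_Z=\mathfrak e\cdot(\nabla_eY_e)|_{e=Z}-\Big(\sum_\beta[G,Z^\beta]p_\beta,\,0\Big)+\text{negligible terms}.
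\]
The commutators have order zero, so they are negligible too. Lemma \ref{action} now gives $\sup\|Y_Z\|_0\le\ep^{-C}\cE^{1/2}+o(1)\cE$. Since $|Z-e|_{W^{1,\infty}}=o(1)$, the same bound holds for $Y_e$. The values of $Y_e$ at $s+1$ pairwise independent vectors $e$ determine all $Y_\beta$. Hence $\cE\le\ep^{-C}\cE^{1/2}+o(1)\cE$, and the claim follows.
\end{proof}

We can now prove the main result of this article.

\begin{theorem}\label{main}
Let $0<\delta<\frac12$ and $A\ge3$, and let $n\ge0$ be Lipschitz with compact support in $\R^2$. Let $k,K\in\mathbb N$, $\theta>0$ and $\varphi\in C_b(\R^2;\R)$. Then there is $\ep_0>0$ such that, for $\ep\le\ep_0$ and $\ep^{-3}\le L\le\ep^{-A}$, the following holds with probability at least $1-\ep^K$.
\begin{enumerate}
\item The water-waves problem \eqref{wwe} with data \eqref{data} has a unique smooth solution $U=(\zeta,\psi)$ on $[0,\ep^{-3+\delta}]$. On this interval,
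\[
|\zeta-\ep\zeta^{(1)}|_{W^{k,\infty}}+\big||D|^{1/2}(\psi-\ep\psi^{(1)})\big|_{W^{k,\infty}}\le\ep^{1+\delta/4},
\]
where $(\zeta^{(1)},\psi^{(1)})$ has the amplitudes $\sqrt{n(\xi)}\,g_\xi\,\ee^{-\ii t(\omega(\xi)+\ep^2\nu(\xi))}$, with $\nu$ as in \eqref{nu}.
\item For all $t\in[\ep^{-2-\delta},\ep^{-3+\delta}]$,
\[
\big|\cS_\varphi(U(t))-\cS_\varphi(U(0))-\ep^4t\,\langle\cC(n),\varphi\rangle\big|\le\theta\,\ep^4t,
\]
where $\cC$ is Hasselmann's collision operator \eqref{coll}.
\end{enumerate}
\end{theorem}

\begin{proof}
We choose first $s$ large and then $M$ large. Let $W=U-U_a$, and suppose that \eqref{boot} holds on $[0,T]$. By Lemma \ref{high}, $|W|_{H^{s-1/4}}\le\ep^{-C}$. We have $(\pl_t-F'(U_a))W=f$ with
\[
f=\big(F(U)-F(U_a)-F'(U_a)W\big)-\big(\pl_tU_a-F(U_a)\big).
\]
By analyticity of $F'$, the first bracket is $O(|W|_{H^{k_0+4}}^2)$ in $H^1$. Interpolation and \eqref{resid} give $|f|_{H^1}\le\ep^{-C}(|W|_{H^{-1}}^{3/2}+\rho^M)$. By Lemma \ref{stab}, $y(t)=\sup_{[0,t]}|W|_{H^{-1}}$ satisfies
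\[
y\le\ep^{-C}(y^{3/2}+\rho^M),\qquad y(0)=0 .
\]
As $C$ is independent of $M$, continuity gives $y\le2\ep^{-C}\rho^M$ for large $M$. Interpolating with the bound in $H^{s-1/4}$, we can make $|W|_{H^{s-1/2}}$ smaller than any prescribed power of $\ep$ by increasing $M$. This improves \eqref{boot}. Since also $\mathfrak a=1+o(1)$, the solution extends to $[0,T_*]$.

Statement (1) now follows from \eqref{sup}, because $\ep^2/h=\ep^{1+\delta/3}$ for $T=T_*$. Statement (2) follows from Proposition \ref{kin}, because $|\cS_\varphi(U)-\cS_\varphi(U_a)|\le\ep^{-C}|W|_{H^1}$.
\end{proof}

{\sc Remark \ref{S4}.1.}
\begin{enumerate}
\item The theorem concerns the full equations, without truncation or dissipation. The data and the spectrum are given in the physical variables, and no genericity of the torus is assumed. The total energy is of order $\ep^2L^2\ge\ep^{-4}$.
\item We do not reach the kinetic time $\ep^{-4}$. On our interval the spectrum changes by a small amount, so we obtain Hasselmann's equation to first order in $\tau=\ep^4t$.
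\item The exponent $3$ is the natural limit for constant frequencies. By (2) of the theorem, the spectrum drifts by $\ep^4t$. This should change the frequencies by $\ep^6t$ and the phases by $\ep^6t^2$, which is of order one at $t=\ep^{-3}$.
\end{enumerate}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{DN}]
We flatten the fluid domain by a vertical shift to $\T\times\{y<0\}$. The Dirichlet form becomes $\int(\mathrm{Id}+Q)\nabla_{x,y}\phi\cdot\nabla_{x,y}\phi$, with
\[
Q=\begin{pmatrix}0&-\nabla\zeta\\-\nabla\zeta^T&|\nabla\zeta|^2\end{pmatrix}.
\]
Let $E=\nabla_{x,y}\ee^{y|D|}|D|^{-1/2}$. Let $\Pi$ be the orthogonal projection onto the gradients of functions vanishing at $y=0$. The potential satisfies $\nabla_{x,y}\phi=E|D|^{1/2}\psi-\Pi Q\nabla_{x,y}\phi$. Therefore
\begin{equation}\label{neumann}
|D|^{-1/2}G[\zeta]|D|^{-1/2}=E^*(\mathrm{Id}+Q)(\mathrm{Id}+\Pi Q)^{-1}E .
\end{equation}
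After reflection in $y$, $\Pi$ has the symbol $(\xi,\tau)\otimes(\xi,\tau)/(|\xi|^2+\tau^2)$. Thus $E$ and $\Pi$ are Fourier multipliers in $x$, with values in $L^2_y$ and in the operators on $L^2_y$, and they satisfy Mikhlin's condition. By the Hilbert-valued multiplier theorem they are bounded on $W^{k,p_0}$ and $H^s$, uniformly in $L$. The Neumann series in \eqref{neumann} proves (1).

For (2), the flattened Laplacian is $(\nabla-\nabla\zeta\,\pl_y)^2+\pl_y^2$. Its characteristic root with positive real part is $\mu=(\ii\nabla\zeta\cdot\xi+\ell)/(1+|\nabla\zeta|^2)$. The usual Poisson parametrix is $\chi(y)\mathrm{Op}\big(\ee^{y\mu}(1+\sum_{j\le j_0}c_j)\big)\psi$, cut off to $|\xi|\ge1$. The $c_j$ are polynomials in $y$ vanishing at $y=0$, of order $-j$, and $\chi$ is a cutoff near $y=0$. For large $j_0$ the error is supported in $-1\le y\le0$ and bounded in $H^{\kappa+2}$ by $C|\psi|_{H^{-\kappa}}$. We correct it by the Lax-Milgram lemma, Poincar\'e's inequality in this strip, and elliptic regularity. All constants depend only on $L^\infty$-norms of derivatives of $\nabla\zeta$. The conormal derivative of the parametrix gives the symbol. Low frequencies of $\psi$ are covered by (1).
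\end{proof}

\begin{proof}[Proof of Lemma \ref{NF}]
By \eqref{neumann}, all Taylor terms $H_d$, $d\ge3$, of $H$ are admissible. Poisson brackets preserve admissibility. The expansion of $G$ (see \cite{La}) gives
\begin{align*}
H_3&=\frac1{2\sqrt2}\sum_{\rm cyclic}\iota_1\iota_2\,(\xi_1\cdot\xi_2+|\xi_1||\xi_2|)\,\frac{|\xi_3|^{1/4}}{|\xi_1|^{1/4}|\xi_2|^{1/4}},\\
H_4&=-\frac14{\sum}'\iota_1\iota_2\,(|\xi_1||\xi_2|)^{3/4}(|\xi_3||\xi_4|)^{1/4}\big(|\xi_1+\xi_3|+|\xi_1+\xi_4|-|\xi_1|-|\xi_2|\big),
\end{align*}
where $\sum'$ runs over the six choices of the pair labelled $\{1,2\}$.

Put $\Phi=\sum\iota_j\omega(\xi_j)$, and let $\mu_1\le\mu_2$ be the two smallest $|\xi_j|$. We omit polynomial factors in $\max\langle\xi_j\rangle$. For three modes,
\begin{equation}\label{cubic}
|H_3|\lesssim\mu_1^{3/4},\quad|\nabla H_3|\lesssim\mu_1^{-1/4},\quad|\Phi|\gtrsim\mu_1^{1/2},\quad|\nabla\Phi|\lesssim\mu_1^{-1/2}.
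\end{equation}
These bounds follow from $\xi_1\cdot\xi_2+|\xi_1||\xi_2|\le\min(2|\xi_1||\xi_2|,\frac12|\xi_3|^2)$ and from $\sqrt a+\sqrt b-\sqrt{a+b}\ge(2-\sqrt2)\sqrt a$ for $a\le b$. So the generator with symbol $\ii H_3/\Phi$ is admissible. Its formal time-one flow removes $H_3$ and replaces $H_4$ by
\[
\tilde H_4=H_4+\frac12{\sum}'\sum_{\iota=\pm}\iota\,\frac{H_3(\alpha_1,\alpha_2,\beta)\,H_3(\alpha_3,\alpha_4,\bar\beta)}{\Phi(\alpha_3,\alpha_4,\bar\beta)},\qquad\beta=(\iota,-\xi_1-\xi_2).
\]
Terms with $\xi_1+\xi_2=0$ are absent. By \eqref{cubic} this agrees with their continuous extension.

The last bracket in $H_4$ is $O(\min(|\xi_3|,|\xi_4|))$, so $|H_4|\lesssim\mu_1^{3/4}$. In each product in $\tilde H_4$, one triple contains a momentum of modulus at most $\mu_1$, and the other contains one of modulus at most $2\mu_2$. Hence $|\tilde H_4|\lesssim\mu_1^{1/4}\mu_2^{1/2}$. If at least three signs agree, the square-root inequality gives $|\Phi|\gtrsim\mu_2^{1/2}$. A second admissible generator, with symbol $\ii\tilde H_4/\Phi$, therefore removes these sign patterns. This defines $\Psi$, and $K_4$ is the restriction of $\tilde H_4$ to two signs $+$ and two signs $-$. In particular $\cT(\xi,\xi,\xi,\xi)=|\xi|^3$, which is Stokes' frequency correction.

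In $\cT(\xi,\eta,\xi,\eta)$, the two triples of each product have the same moduli. By \eqref{cubic} these terms have bounded gradient. In each term of $H_4$, the variable $\xi$ enters through a Lipschitz function times $|\xi|$ or $|\xi|^{3/2}$, or through $|\xi|^{1/2}$ times a Lipschitz function vanishing at $\xi=0$. This proves the last assertion.
\end{proof}

\end{document}
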